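# Of Slopes and Sorting: Threshold Mixtures, Directed Poincaré Inequalities, and the Distance to Monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A directed Poincaré inequality bounds the distance from a function to the monotone functions by the size of its decreasing slopes. For Boolean functions, the inequality with the Euclidean norm of the slopes is the basis of near-optimal monotonicity testing. For real-valued functions in $L^1$, the known bounds lose a factor that grows with the dimension. Ferreira Pinto Jr. (2023) conjectured that no such factor is needed on the solid cube.

We prove this conjecture with the optimal constant $1/2$. On the discrete cube we prove the inequality with constant $\pi$, which removes the factor $\sqrt{\log n}$ from the bound of Chakrabarty et al. (2025). In Gaussian space we find a single monotone approximation that obeys the Maurey–Pisier bound under every convex loss.

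The proofs sort the function along its coordinates at random times. The effect of sorting on any convex loss is controlled by a mixture of finitely many threshold patterns, and these patterns generate a martingale.

## 1 Introduction

In property testing and in shape-constrained inference, one often needs to infer a global departure from monotonicity from local evidence. Let $f$ be a real function on the discrete cube $\{0,1\}^n$ or the solid cube $(0,1)^n$, each with the uniform distribution. Call a function *monotone* if it is nondecreasing in every coordinate. The global quantity of interest is

$$
\operatorname{dist}_p(f)=\inf\{\|f-m\|_p:\ m\text{ monotone}\}.
$$

The local quantity is the *directed gradient* $\nabla^-f$, which records the slopes of the wrong sign. On the solid cube its components are $(-\partial_jf)_+$. On the discrete cube they are $(f(x)-f(x^j))_+\,\mathbb 1(x_j=0)$, where $x^j$ is $x$ with the $j$th bit flipped. Writing $|\cdot|$ for the Euclidean norm, we ask whether

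$$
\operatorname{dist}_1(f)\le C\;\mathbb E\,|\nabla^-f| \tag{1}
$$

holds with a constant that does not depend on $n$. The undirected counterpart, with constants in place of monotone functions and the full gradient on the right, is classical (Talagrand 1993; Bobkov and Houdré 1997).

For Boolean functions on the discrete cube, Goldreich et al. (2000) proved (1) with the $\ell_1$ norm of the gradient. Khot, Minzer, and Safra (2018) obtained the Euclidean norm up to a logarithmic factor, and derived a monotonicity tester with about $\sqrt n$ queries. Pallavoor, Raskhodnikova, and Waingarten (2022) removed the logarithmic factor from the inequality.

The real-valued case has proved harder. For Lipschitz functions on the solid cube, Ferreira Pinto Jr. (2023) established the $\ell_1$ version, which gives (1) with $C$ of order $\sqrt n$, and conjectured that $C$ can be taken universal. Ferreira Pinto Jr. (2024) proved the $L^2$ analogue and left the $L^1$ conjecture open. The $L^2$ inequality on the discrete cube is due to Fei and Ferreira Pinto Jr. (2025). Also on the discrete cube, Chakrabarty et al. (2025) proved (1) with $C$ of order $\sqrt{\log n}$, by applying the Boolean inequality to the level sets of $f$. These are the strongest results on (1) of which we are aware.

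We prove that

$$
\operatorname{dist}_1(f)\le \pi\;\mathbb E\,|\nabla^-f|\ \text{ on }\{0,1\}^n,
\qquad
\operatorname{dist}_1(f)\le \tfrac12\;\mathbb E\,|\nabla^-f|\ \text{ on }(0,1)^n .
$$

The second constant is best possible. The Boolean theorem is not used, and we recover it with a short proof.

Our use of thresholds echoes an idea from forecast evaluation. Ehm, Gneiting, Jordan, and Krüger (2016) showed that consistent scoring functions for quantiles and expectiles are mixtures of elementary scores indexed by a threshold. For a given data set, a comparison under all of these scoring functions therefore reduces to finitely many extremal comparisons. Summation by parts gives a similar reduction for the chord slopes of a convex loss. The slopes that arise in our problem depend on random data in an intractable way, but they are always a mixture of $n+1$ fixed threshold patterns. It suffices to control the worst pattern, and a martingale inequality does so without any loss in the dimension.

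Section 2 introduces the sorting process and the mixture representation. Section 3 states the inequalities, together with consequences for product measures and for routing. Examples are in Section 4, and Section 5 discusses what remains open. All proofs are given in the Appendix.

## 2 Random sorting and mixture representations

Throughout this section, $f$ is a real function on $\{0,1\}^n$.

### 2.1 Violations and charges

For a point $x$ with $x_j=0$, the *violation* on the edge $\{x,x^j\}$ is $(f(x)-f(x^j))_+$. The directed gradient assigns each violation to the lower endpoint of its edge. In applications one needs the freedom to assign it to either endpoint, as in the robust inequality of Khot et al. (2018). We also allow it to be split.

**Definition 1.** *A* charge *for $f$ is a map $c:\{0,1\}^n\to[0,\infty)^n$ such that*

$$
c_j(x)+c_j(x^j)\ge f(x)-f(x^j)\qquad\text{whenever }x_j=0 .
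$$

*The associated* signed charge *is $\gamma_j(x)=(1-2x_j)\,c_j(x)$.*

Thus $\nabla^-f$ is a charge. So is $c_j=|f-g_j|$, whenever each $g_j$ is nondecreasing in the $j$th coordinate.

### 2.2 Sorting at random times

The sorting operator of Goldreich et al. (2000) is

$$
\sigma_ju(x)=\begin{cases}\min\{u(x),u(x^j)\},&x_j=0,\\ \max\{u(x),u(x^j)\},&x_j=1.\end{cases}
$$

Let $\tau_1,\dots,\tau_n$ be independent clocks, each uniform on $(0,1)$. Start from $f$, apply $\sigma_j$ at time $\tau_j$, and let $h_t$ be the function obtained by time $t$. Let $h_t^{(j)}$ be the function obtained when $\sigma_j$ is omitted. It does not depend on $\tau_j$, and it equals $h_t$ if $\tau_j>t$. We write $\mathbb E_\tau$ for the expectation over the clocks, and $\mathbb E$ for the expectation over both the clocks and a uniform point $x$.

**Lemma 1.**

*(a) Suppose that $\tau_j\le t$. Then $h_t(x)\le\sigma_jh_t^{(j)}(x)$ if $x_j=0$, and $h_t(x)\ge\sigma_jh_t^{(j)}(x)$ if $x_j=1$.*

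*(b) The function $m=\mathbb E_\tau h_{1/2}$ is monotone.*

Part (a) has a natural interpretation. The number $h_t(x)$ is the value of a game with payoff $f$, in which the coordinates whose clocks have rung are reset in reverse order. A minimizing player resets those with $x_j=0$, and a maximizing player resets the others. The lemma says that a player cannot gain by moving first.

Sorting along random sets of coordinates goes back to Khot et al. (2018). The use we make of Lemma 1 is to bound the effect of the latest sort by the covariance between $h_t$ and one clock. To this end, put

$$
D_t=f-h_t,\qquad \xi_j(t)=\frac{\mathbb 1(\tau_j\le t)-t}{t(1-t)} .
$$

For fixed $t$, the $\xi_j(t)$ are independent, with mean zero and variance $1/(t(1-t))$.

**Proposition 1.** *Let $\phi_t(z)$ be convex in $z\in\mathbb R$ and absolutely continuous in $t\in[0,1]$. For every charge $c$ and every $t\in[0,1]$,*

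$$
\mathbb E\,\phi_t(D_t)\le\phi_0(0)+\int_0^t\mathbb E\Big[(\partial_s\phi_s)(D_s)+\sum_{j=1}^n\xi_j(s)\big\{\phi_s(D_s)-\phi_s(D_s-\gamma_j)\big\}\Big]\,ds. \tag{2}
$$

The variables $\xi_j$ are those of Russo's (1981) formula. Their use here is modeled on the proof of the undirected inequality by Ivanisvili, van Handel, and Volberg (2020).

### 2.3 Mixture representation

The sum in (2) is not a sum of independent terms, because $D_s$ depends on all the clocks. The following representation removes this difficulty. For $k=0,\dots,n$, define the elementary pattern

$$
e_k(j)=\begin{cases}+1,&j\le k,\\-1,&j>k.\end{cases}
$$

**Proposition 2.** *Let $\gamma_1\le\dots\le\gamma_n$ and $z$ be real numbers. Let $\phi$ be convex, and $L$-Lipschitz on an interval that contains $z$ and every $z-\gamma_j$. Then there is a probability vector $(\lambda_0,\dots,\lambda_n)$ such that*

$$
\phi(z)-\phi(z-\gamma_j)=L\,\gamma_j\sum_{k=0}^n\lambda_k\,e_k(j)\qquad(j=1,\dots,n). \tag{3}
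$$

*Consequently, for any real $\xi_1,\dots,\xi_n$, with $S_0=0$ and $S_k=\sum_{j\le k}\xi_j\gamma_j$,*

$$
\sum_{j=1}^n\xi_j\{\phi(z)-\phi(z-\gamma_j)\}\le L\,R,\qquad R=\max_{0\le k\le n}(2S_k-S_n). \tag{4}
$$

*If the $\xi_j$ are independent with mean zero and variance $v^2$, then $\mathbb E R\le2v|\gamma|$.*

The mixing weights depend on $\phi$ and $z$, but $R$ does not. We may therefore apply (4) with the random value $z=D_s(x)$. In doing so we arrange the coordinates by increasing $\gamma_j(x)$, an order that depends on $x$ but not on the clocks.

## 3 Directed Poincaré inequalities

### 3.1 The two cubes

**Theorem 1a (discrete cube).** *For every $f:\{0,1\}^n\to\mathbb R$ and every charge $c$,*

$$
\operatorname{dist}_1(f)\le\pi\;\mathbb E\,|c| .
$$

*Moreover, $\operatorname{dist}_p(f)\le18\max(p,2)^{3/2}\,(\mathbb E|c|^p)^{1/p}$ for $1\le p<\infty$. The same monotone function $m=\mathbb E_\tau h_{1/2}$ satisfies all of these bounds.*

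**Theorem 1b (solid cube).** *For every Lipschitz function $f:(0,1)^n\to\mathbb R$,*

$$
\operatorname{dist}_1(f)\le\tfrac12\;\mathbb E\,|\nabla^-f| .
$$

*For every $n$, the constant $1/2$ is best possible.*

Theorem 1b settles the conjecture of Ferreira Pinto Jr. (2023). Theorem 1a with $c=\nabla^-f$ is the inequality of Chakrabarty et al. (2025) without the factor $\sqrt{\log n}$. The discrete result extends to biased coordinates, with no dependence on the biases.

**Corollary 1 (product measures).** *Let $\mu$ be any product probability measure on $\{0,1\}^n$. For every $f$ and every charge $c$, there is a monotone $m$ with $\mathbb E_\mu|f-m|\le2\pi\,\mathbb E_\mu|c|$.*

### 3.2 Dominance under all convex losses

Theorem 1b follows from a stronger statement in Gaussian space. Let $Z$ be standard normal in $\mathbb R^n$, and let $\zeta$ be an independent standard normal scalar.

**Theorem 2.** *For every Lipschitz function $F:\mathbb R^n\to\mathbb R$ there is a monotone function $M$ such that*

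$$
\mathbb E\,\phi\big(F(Z)-M(Z)\big)\le\mathbb E\,\phi\Big(\frac\pi2\,|\nabla^-F(Z)|\,\zeta\Big) \tag{5}
$$

*for every convex $\phi:\mathbb R\to\mathbb R$.*

With $\mathbb EF$ in place of $M$ and $\nabla F$ in place of $\nabla^-F$, this is the inequality of Maurey and Pisier (Pisier 1986). The directed version thus holds with the same constant. Since $M$ does not depend on $\phi$, (5) is a dominance relation across a whole class of losses. As in Ehm et al. (2016), we verify it on the extremal members of the class.

### 3.3 Routing

Chakrabarty and Seshadhri (2025) proposed to understand directed isoperimetry through flows with vertex constraints. The dual of Theorem 1a is a result of this kind. A *flow* assigns a nonnegative number to each edge of the cube, with all edges directed upward.

**Corollary 2 (routing).** *Let $A,B\subset\{0,1\}^n$ be disjoint, and suppose that there is a bijection $\beta:A\to B$ with $x\le\beta(x)$ coordinatewise. Then there is a flow with net outflow $\mathbb 1_A-\mathbb 1_B$ such that, at every vertex, the flows on the incident edges have Euclidean norm at most $\pi$.*

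## 4 Examples

### 4.1 Boolean functions

Let $f$ take values in $\{0,1\}$. Assign each violated edge to one of its endpoints, and let $N(x)$ count the edges assigned to $x$. The indicators of the assignment form a charge with $|c|^2=N$.

At a given $x$, all nonzero $\gamma_j(x)$ equal $2f(x)-1$. For $\phi(z)=|z|$, the sum in (2) is therefore at most $|S_n|$, and $\mathbb E_\tau|S_n|\le\sqrt{N(x)/(s(1-s))}$. Integration over $s\le1/2$ gives

$$
\operatorname{dist}_1(f)\le\frac\pi2\;\mathbb E\sqrt N .
$$

This is the robust inequality of Khot et al. (2018), in the form due to Pallavoor et al. (2022), with an explicit constant.

### 4.2 Slopes of many sizes

The distance $\operatorname{dist}_1(f)$ is the integral over $\theta$ of the distances of the indicators $\mathbb 1(f>\theta)$ (Berman, Raskhodnikova, and Yaroslavtsev 2014). Applying the Boolean inequality at each level bounds it by a multiple of

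$$
\mathbb E\int_0^\infty\sqrt{\#\{j:(\nabla^-f)_j>r\}}\;dr .
$$

For $f(x)=-\sum_jj^{-1/2}x_j$, this has order $\log n$, whereas $\mathbb E|\nabla^-f|$ has order $\sqrt{\log n}$. The loss arises because each level is allowed its own worst case. In (4), all levels share a single maximum.

### 4.3 Lipschitz functions

Suppose that $f$ is $L$-Lipschitz on the solid cube with respect to the Euclidean norm, and that $\operatorname{dist}_1(f)\ge\varepsilon$. By Theorem 1b, some partial derivative is negative on a set of volume at least $2\varepsilon/L$. Hence $\lceil L/\varepsilon\rceil$ gradient evaluations at random points expose a violation with probability at least $1-e^{-2}$, in any dimension. The $\ell_1$ and $L^2$ inequalities give the order $\min(\sqrt n\,L/\varepsilon,\,L^2/\varepsilon^2)$.

In Gaussian space, suppose that $F$ is Lipschitz and $|\nabla^-F|\le1$. Exponential functions $\phi$ in (5) give

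$$
\mathbb P\big(|F(Z)-M(Z)|\ge r\big)\le2e^{-2r^2/\pi^2}.
$$

So $F$ concentrates around a monotone function, however steep its increasing slopes may be.

## 5 Discussion

We have shown that the directed $L^1$ Poincaré inequality holds for real-valued functions with the Euclidean norm and a dimension-free constant. The argument has two parts. Lemma 1 converts violations into covariances with independent clocks. The mixture representation then replaces a data-dependent vector of slopes by the worst of $n+1$ threshold patterns.

Some questions remain. We do not claim that the constant $\pi$ or the order $p^{3/2}$ in Theorem 1a is optimal. On grids with more than two points per side, Black, Chakrabarty, and Seshadhri (2023) proved a Boolean inequality that counts violations between arbitrary points of an axis-parallel line, at a loss logarithmic in the side length. Our method does not remove that loss. Lemma 1 uses the fact that sorting two numbers produces a minimum and a maximum, and an intermediate order statistic is neither.

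## Appendix: Proofs

We repeatedly use the identity $\int_0^tds/\sqrt{s(1-s)}=2\arcsin\sqrt t$. Its value is $\pi/2$ at $t=1/2$ and $\pi$ at $t=1$.

### A1 Proof of Lemma 1

View a function on the cube as a pair of functions of the coordinates other than $j$, one for $x_j=0$ and one for $x_j=1$. For $i\ne j$, the operator $\sigma_i$ acts on both members of the pair by the same order-preserving map.

Suppose that $\tau_j\le t$. Let $(w_0,w_1)$ be the function just before time $\tau_j$, and let $\Psi$ be the composition of the maps applied during $(\tau_j,t]$. Then

$$
h_t^{(j)}=(\Psi w_0,\Psi w_1),\qquad h_t=\big(\Psi(w_0\wedge w_1),\Psi(w_0\vee w_1)\big).
$$

Since $\Psi$ preserves order, $\Psi(w_0\wedge w_1)\le\Psi w_0\wedge\Psi w_1$ and $\Psi(w_0\vee w_1)\ge\Psi w_0\vee\Psi w_1$. This is (a).

For (b), let $x_j=0$ and $u=h^{(j)}_{1/2}$. If $\tau_j>1/2$, then $h_{1/2}=u$. Otherwise, (a) gives $h_{1/2}(x)\le u(x^j)$ and $h_{1/2}(x^j)\ge u(x)$. The two cases have probability $1/2$ each and are independent of $u$. Hence

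$$
m(x)\le\tfrac12\,\mathbb E_\tau\big[u(x)+u(x^j)\big]\le m(x^j).\qquad\square
$$

### A2 Proof of Proposition 1

Fix a convex function $\phi$ and a direction $j$, and put

$$
\psi_x(z)=\phi(z)-\phi(z-\gamma_j(x)).
$$

By convexity, $\psi_x$ is nondecreasing if $x_j=0$ and nonincreasing if $x_j=1$.

*Step 1: a single sort.* We claim that, for every function $u$,

$$
\sum_x\big[\phi(f-\sigma_ju)-\phi(f-u)\big](x)\le\sum_x\big[\psi_x(f-\sigma_ju)-\psi_x(f-u)\big](x). \tag{6}
$$

Consider an edge with lower endpoint $x$ and upper endpoint $y=x^j$. If $u(x)\le u(y)$, it contributes zero to both sides. Otherwise $\sigma_j$ swaps the two values, and the function

$$
\Lambda(a)=\phi(a-u(y))-\phi(a-u(x))
$$

is nondecreasing. The edge contributes $\Lambda(f(x))-\Lambda(f(y))$ to the left side of (6), and

$$
\big[\Lambda(f(x))-\Lambda(f(x)-c_j(x))\big]+\big[\Lambda(f(y)+c_j(y))-\Lambda(f(y))\big]
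$$

to the right side. The definition of a charge gives $f(x)-c_j(x)\le f(y)+c_j(y)$. The second contribution is therefore at least the first, which proves (6).

*Step 2: a covariance.* Let $0<s<1$ and $u=h_s^{(j)}$, and fix $x$. If $\tau_j>s$, then $D_s=f-u$. If $\tau_j\le s$, then Lemma 1(a) and the monotonicity of $\psi_x$ give

$$
\psi_x(D_s(x))\ge\psi_x\big(f(x)-\sigma_ju(x)\big),
$$

for either value of $x_j$. As $u$ is independent of $\tau_j$, we have at the point $x$

$$
\begin{aligned}
\mathbb E_\tau\big[\psi_x(f-\sigma_ju)-\psi_x(f-u)\big]
&\le\mathbb E_\tau[\psi_x(D_s)\mid\tau_j\le s]-\mathbb E_\tau[\psi_x(D_s)\mid\tau_j>s]\\
&=\mathbb E_\tau\big[\xi_j(s)\,\psi_x(D_s)\big].
\end{aligned} \tag{7}
$$

*Step 3: integration.* The process $\phi_t(D_t(x))$ starts at $\phi_0(0)$, changes at the rate $(\partial_t\phi_t)(D_t(x))$ between clock times, and jumps at the clock times. If $\tau_j=s$, then the function just before the jump is $h_s^{(j)}$. Since $\tau_j$ is uniform and independent of the other clocks, the expected total of the jumps up to time $t$ is

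$$
\sum_{j=1}^n\int_0^t\mathbb E\big[\phi_s(f-\sigma_jh_s^{(j)})-\phi_s(f-h_s^{(j)})\big]\,ds .
$$

Applying (6) and (7) with $\phi=\phi_s$ yields (2). $\square$

### A3 Proof of Proposition 2

We may assume that $L>0$. For $\gamma_j\ne0$, let $w_j=(\phi(z)-\phi(z-\gamma_j))/\gamma_j$. These chord slopes lie in $[-L,L]$, and by convexity they are nonincreasing in $j$. For $\gamma_j=0$, choose $w_j$ so as to preserve both properties.

Put $w_0=L$, $w_{n+1}=-L$, and $\lambda_k=(w_k-w_{k+1})/(2L)$. Then $\lambda$ is a probability vector, and

$$
\sum_k\lambda_ke_k(j)=\frac{w_j+L}{2L}-\frac{L-w_j}{2L}=\frac{w_j}L .
$$

This proves (3). Since $\sum_j\xi_j\gamma_je_k(j)=2S_k-S_n$, inequality (4) follows.

The last assertion is a case of a maximal inequality of Dubins and Schwarz (1988), which we prove for completeness. Let $U_k=\max_{0\le i\le k}S_i-S_k$. Then $U_k=(U_{k-1}-\xi_k\gamma_k)_+$. By independence, $\mathbb EU_k^2\le\mathbb EU_{k-1}^2+v^2\gamma_k^2$, so that $\mathbb EU_n^2\le v^2|\gamma|^2$. As $R=2U_n+S_n$ and $\mathbb ES_n=0$, we obtain $\mathbb ER\le2v|\gamma|$. $\square$

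### A4 Proof of Theorem 1a

The function $m=\mathbb E_\tau h_{1/2}$ is monotone by Lemma 1, and $\|f-m\|_p^p\le\mathbb E|D_{1/2}|^p$ by Jensen's inequality. Let $S_k(s)$ and $R(s)$ be the quantities in (4), formed from $\xi_j(s)$ and $\gamma_j(x)$.

Take $\phi_t(z)=|z|$ in Proposition 1, and apply Proposition 2 with $L=1$ at each $x$. This gives

$$
\mathbb E|D_t|\le\int_0^t\mathbb ER(s)\,ds\le2\,\mathbb E|c|\int_0^t\frac{ds}{\sqrt{s(1-s)}} . \tag{8}
$$

The choice $t=1/2$ proves the first assertion.

Now take $\phi_t(z)=|z|^p$ and $\kappa=(\mathbb E|c|^p)^{1/p}$. If $\kappa=0$, then $f$ is monotone and $m=f$, so assume that $\kappa>0$. We may use $L=p(|D_s|+|c|)^{p-1}$ in (4). By the inequalities of Hölder and Minkowski,

$$
\|D_t\|_p^p\le V(t)^p:=p\int_0^t\big(\|D_s\|_p+\kappa\big)^{p-1}\|R(s)\|_p\,ds .
$$

At almost every $t$ with $V(t)\ge p\kappa$, we have $V'(t)\le(1+1/p)^{p-1}\|R(t)\|_p\le e\|R(t)\|_p$. Therefore

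$$
V(1/2)\le p\kappa+e\int_0^{1/2}\|R(s)\|_p\,ds .
$$

Let $q=\max(p,2)$. For independent centered variables, $\|\sum_jX_j\|_q^2\le(q-1)\sum_j\|X_j\|_q^2$ (Rio 2009). We also have $0\le R\le3\max_k|S_k|$. Applying Doob's inequality conditionally on $x$ gives

$$
\|R(s)\|_p\le6\sqrt q\,\kappa\,\|\xi_1(s)\|_q .
$$

For $s\le1/2$, we have $\|\xi_1(s)\|_q^q=s^{1-q}+(1-s)^{1-q}\le2s^{1-q}$, so that $\int_0^{1/2}\|\xi_1(s)\|_q\,ds\le q$. Hence $V(1/2)\le(p+6e\,q^{3/2})\kappa\le18q^{3/2}\kappa$. $\square$

### A5 Proof of Theorem 2

We pass from the discrete cube to Gaussian space by the central limit theorem, in the manner of Gross (1975). Let $\mathcal K$ be the class of convex functions on $\mathbb R$ whose derivative is bounded and Lipschitz. Put $W=|\nabla^-F(Z)|\,\zeta$.

*Step 1: a reduction.* It suffices to find functions $F_r$ that converge to $F$ in Gaussian $L^2$, and monotone functions $M_r$ that are bounded in $L^2$, such that

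$$
\limsup_{r\to\infty}\mathbb E\,\phi\big(F_r(Z)-M_r(Z)\big)\le\mathbb E\,\phi(\pi W/2)\qquad(\phi\in\mathcal K). \tag{9}
$$

Indeed, let $M$ be a weak limit of a subsequence of the $M_r$. By Mazur's lemma, $M$ is an almost everywhere limit of monotone functions. Their pointwise upper limit is a monotone version of $M$. It is finite everywhere, because it is monotone and finite almost everywhere.

For $\phi\in\mathcal K$, the functional $G\mapsto\mathbb E\phi(G)$ is convex and continuous on $L^2$, and hence weakly lower semicontinuous. So (5) holds on $\mathcal K$, a class that includes the affine functions. By uniform approximation, it holds for the elementary functions $(z-\theta)_+$ and $(\theta-z)_+$.

Every convex $\phi$, with right derivative $\phi'$, has the mixture representation

$$
\phi(z)=\phi(0)+\phi'(0)z+\int_{(0,\infty)}(z-\theta)_+\,d\phi'(\theta)+\int_{(-\infty,0]}(\theta-z)_+\,d\phi'(\theta).
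$$

Tonelli's theorem now gives (5) in general.

*Step 2: discretization.* Assume first that $F$ is twice continuously differentiable, and that $F$ and its first two derivatives are bounded. On the cube with $N=nr$ coordinates $x_{i\ell}$, define

$$
Z_{r,i}(x)=r^{-1/2}\sum_{\ell=1}^r(2x_{i\ell}-1),\qquad f(x)=F(Z_r(x)).
$$

Charge half of each violation to each endpoint. By Taylor's theorem, uniformly in $x$,

$$
c_{i\ell}(x)=r^{-1/2}\big(-\partial_iF(Z_r(x))\big)_++O(r^{-1}),
\qquad
|c(x)|=|\nabla^-F(Z_r(x))|+O(r^{-1/2}). \tag{10}
$$

Fix $\phi\in\mathcal K$ and $\varepsilon>0$. We apply Proposition 1 with

$$
\phi_t(z)=\rho(t)\,\phi\big(z/\rho(t)\big),\qquad\rho(t)=\varepsilon+2\arcsin\sqrt t .
$$

Note that $\rho'(s)$ is the standard deviation of $\xi_j(s)$. Write $Y=D_s/\rho(s)$ and $W_r(s)=\sum_j\xi_j(s)\gamma_j/\rho'(s)$. Then

$$
(\partial_s\phi_s)(D_s)=\rho'(s)\{\phi(Y)-Y\phi'(Y)\}.
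$$

Within distance $\max_jc_j$ of $D_s$, the convex function $z\mapsto\phi_s(z)-\phi'(Y)z$ has Lipschitz constant $O(r^{-1/2})$. The implied constant depends on $F$, $\phi$, and $\varepsilon$ only. Applying (4) to this function gives

$$
\sum_j\xi_j(s)\{\phi_s(D_s)-\phi_s(D_s-\gamma_j)\}\le\rho'(s)\,\phi'(Y)\,W_r(s)+O(r^{-1/2})\,R(s).
$$

By Proposition 2 and (10), $\mathbb ER(s)=O(\rho'(s))$. By convexity, $\phi(Y)+\phi'(Y)(W_r(s)-Y)\le\phi(W_r(s))$. Thus (2) yields

$$
\rho(\tfrac12)\,\mathbb E\,\phi\Big(\frac{D_{1/2}}{\rho(1/2)}\Big)\le\varepsilon\,\phi(0)+\int_0^{1/2}\rho'(s)\,\mathbb E\,\phi(W_r(s))\,ds+O(r^{-1/2}). \tag{11}
$$

*Step 3: the limit.* Fix $s\in(0,1/2]$. Given $x$, the variable $W_r(s)$ is a sum of $N$ independent centered terms of size $O(r^{-1/2})$, with total variance $|c(x)|^2$. Its conditional characteristic function at $\omega$ is therefore $\exp(-\omega^2|c(x)|^2/2)+o(1)$, uniformly in $x$. By (10) and the central limit theorem for $Z_r$, the variable $W_r(s)$ converges in law to $W$.

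The second moments of $W_r(s)$ are bounded uniformly in $r$ and $s$, and $\phi$ is Lipschitz. Hence $\mathbb E\phi(W_r(s))$ converges boundedly to $\mathbb E\phi(W)$, and the integral in (11) tends to $(\pi/2)\,\mathbb E\phi(W)$. Sorting only permutes values, so $|D_{1/2}|\le2\sup|F|$. Letting $r\to\infty$ and then $\varepsilon\to0$, we obtain

$$
\limsup_{r\to\infty}\mathbb E\,\phi(2D_{1/2}/\pi)\le\mathbb E\,\phi(W)\qquad(\phi\in\mathcal K). \tag{12}
$$

By Jensen's inequality, (12) remains true with $f-m$ in place of $D_{1/2}$, where $m=\mathbb E_\tau h_{1/2}$. The function $m$ is monotone. Like $f$, it is invariant under permutations within each block of $r$ coordinates, because the clocks are exchangeable. So $m=\bar m_r\circ Z_r$ for a monotone function $\bar m_r$ on the range of $Z_r$.

Let $T_r$ apply to each coordinate the nondecreasing quantile map from the standard normal law to the law of $Z_{r,i}$. Then $T_r(Z)$ has the law of $Z_r$, and $T_r(z)\to z$ for every $z$. Put $F_r=F\circ T_r$ and $M_r=\bar m_r\circ T_r$. These functions are uniformly bounded, $F_r\to F$ in $L^2$, and $M_r$ is monotone. After a rescaling of $\phi$, (12) gives (9). This proves the theorem for smooth bounded $F$.

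*Step 4: general $F$.* Let $F_r$ be obtained by truncating $F$ at $\pm r$ and mollifying at scale $1/r$. Then $F_r\to F$ in $L^2$, and $\nabla F_r\to\nabla F$ boundedly and almost everywhere. Let $M_r$ be the monotone function that Steps 1 to 3 provide for $F_r$. Taking $\phi(z)=z^2$ in (5) shows that the $M_r$ are bounded in $L^2$. Dominated convergence gives (9), and Step 1 completes the proof. $\square$

### A6 Proof of Theorem 1b

Let $\Phi$ apply the standard normal distribution function to each coordinate, and put $F=f\circ\Phi$. The map $\Phi$ is an order isomorphism that carries the Gaussian measure to the uniform one. By the chain rule, $|\nabla^-F|\le(2\pi)^{-1/2}\,|\nabla^-f|\circ\Phi$ almost everywhere. Theorem 2 with $\phi(z)=|z|$ gives

$$
\operatorname{dist}_1(f)\le\frac\pi2\cdot\sqrt{\frac2\pi}\cdot\frac1{\sqrt{2\pi}}\;\mathbb E|\nabla^-f|=\frac12\,\mathbb E|\nabla^-f| .
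$$

For sharpness, let $f$ depend on $x_1$ only. Let it fall linearly from $1$ to $0$ on $[1/2-\delta,1/2+\delta]$ and be constant on either side, so that $\mathbb E|\nabla^-f|=1$. For $x_1<1/2$, put $x'=x+(1/2,0,\dots,0)$. Every monotone $m$ satisfies

$$
|f(x)-m(x)|+|f(x')-m(x')|\ge f(x)-f(x').
$$

Integration over $\{x_1<1/2\}$ gives $\operatorname{dist}_1(f)\ge1/2-\delta/2$, and $\delta$ can be taken arbitrarily small. $\square$

### A7 Proof of Corollaries 1 and 2

For Corollary 1, draw $x$ and $x'$ independently from $\mu$, and let $J=\{j:x_j\ne x'_j\}$. Let $h^J$ be the result of sorting $f$ in all directions of $J$, in the order of the clocks.

Given the unordered pairs $\{x_j,x'_j\}$, the point $x$ is uniform on the subcube that they span. The components of $c$ in $J$ form a charge on this subcube. Inequality (8) with $t=1$ therefore gives

$$
\mathbb E|f(x)-h^J(x)|\le2\pi\,\mathbb E_\mu|c|.
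$$

By Jensen's inequality, the same bound holds for the function $m(x)$ obtained by averaging $h^J(x)$ over $x'$ and the clocks.

It remains to show that $m$ is monotone. Let $x_j=0$ and $p_j=\mu(x'_j=1)$. Put $u=h^{J\setminus\{j\}}$, which is the same for $x$ and $x^j$ and is independent of $x'_j$. Direction $j$ is sorted with probability $p_j$ at $x$, and with probability $1-p_j$ at $x^j$. The proof of Lemma 1(a) applies to any set of directions, and it gives

$$
m(x)\le(1-p_j)\,\mathbb Eu(x)+p_j\,\mathbb Eu(x^j)\le m(x^j).
$$

For Corollary 2, let $\mathcal F$ be the compact convex set of flows whose norm at every vertex is at most $\pi$. Fix any function $f$. Minimizing $\pi\sum_x|c(x)|$ over charges is a convex program with strictly feasible linear constraints. Its Lagrange multipliers form a flow $\Theta$, and strong duality reads

$$
\pi\min_c\sum_x|c(x)|=\max_{\Theta\in\mathcal F}\ \sum_{x\to y}\Theta_{xy}\big(f(x)-f(y)\big)
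=\max_{\Theta\in\mathcal F}\ \sum_xf(x)\operatorname{div}\Theta(x),
$$

where $\operatorname{div}\Theta$ denotes the net outflow. As $A$ and $B$ are disjoint, every monotone $m$ satisfies

$$
\sum_xf(x)(\mathbb 1_A-\mathbb 1_B)(x)=\sum_{x\in A}\big(f(x)-f(\beta(x))\big)\le\sum_x|f(x)-m(x)| .
$$

By Theorem 1a, the left side is at most $\max_{\Theta\in\mathcal F}\sum_xf(x)\operatorname{div}\Theta(x)$. Since $f$ is arbitrary, no hyperplane strictly separates $\mathbb 1_A-\mathbb 1_B$ from the compact convex set $\operatorname{div}\mathcal F$. Hence it belongs to that set. $\square$
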